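\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,a4}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\gap}{\vglue.5truecm}

\title{The Mayer series of the hard sphere gas.\\ Exact asymptotics in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the singularity that limits the Mayer series of hard spheres in every
sufficiently high dimension $d$. The density has a square-root singularity at activity $-R$,
the $n$-th coefficient is asymptotic to a multiple of $(-R)^{-n}n^{-5/2}$, and $R$ exceeds
the classical bound by a relative amount $O(0.88^d)$. The same holds for every integrable,
radially non-increasing repulsive potential, at every temperature. The same exponent governs
the hard-core gas on $\Z^d$. For these gases this proves the conjectured universality of the
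repulsive-core singularity in high dimension.
\end{abstract}

\vskip.5cm

Fern\'andez, Procacci and Scoppola \cite{FPS} used a tree identity to enlarge the disc of
activities in which the hard-sphere pressure is known to be analytic. Here a tree identity is
used to find, in high dimension, the true radius of that disc up to an exponentially small
error, together with the exact form of the singularity on its boundary.

\gap

Consider particles in $\R^d$ or $\Z^d$ with an even pair potential $U\ge0$, which includes the
inverse temperature. Put $f=1-e^{-U}$ and assume $0<V=\int f<\infty$. On $\Z^d$ integrals over
positions are sums. For hard spheres $f$ is the indicator of a ball and $V$ is the excluded
volume. Near activity $z=0$ the pressure is
$$
P(z)=\sum_{n\ge1}b_nz^n,\qquad
b_n=\frac1{n!}\int dx_2\cdots dx_n\sum_{g}\prod_{ab\in g}\bigl(-f(x_a-x_b)\bigr),
$$
where $g$ runs over the connected graphs on $\{1,\dots,n\}$. The density is $\rho=zP'$, and
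$R$ denotes the radius of convergence. The $b_n$ alternate in sign, so $-R$ is a singular
point. The classical estimates \cite{Gr,Ru} read
\begin{equation}\label{classical}
1/e\;\le\;VR\;\le\;1 ,
\end{equation}
and \cite{FPS} improves the lower one. Much longer intervals of the positive axis are now
known to be free of singularities \cite{MP,GJ}, but these results do not concern the point $-R$.

Poland \cite{Po} and Lai and Fisher \cite{LF} conjectured that this point is a universal
critical point: the singular part of $P$ should be $(1+z/R)^{\phi}$, with $\phi$ independent of
the short-range potential. Lai and Fisher identified it with the Yang--Lee edge, for which
Fisher \cite{Fi} predicted a value equivalent to $\phi=3/2$ when $d>6$. A formal large-$d$
analysis of hard spheres is given in \cite{FrP}. The closest rigorous results are those of
Brydges and Imbrie \cite{BI}, who showed that $b_n$ counts continuum branched polymers in
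dimension $d+2$, and of Hara and Slade \cite{HS1,HS2}, who proved the corresponding $n^{-5/2}$
law for a different model, high-dimensional lattice trees. We know of no earlier determination
of $\phi$ for hard spheres in any dimension $d\ge2$.

We shall prove that, for hard spheres in all large dimensions,
\begin{equation}\label{main}
eVR=1+O(0.88^d),\qquad
b_n\sim(-1)^{n-1}\,\frac{A}{V}\,R^{-n}\,n^{-5/2}\quad(n\to\infty),
\end{equation}
with $A>0$. This follows from a criterion that applies to any repulsive potential and involves
a single number,
\begin{equation}\label{lambda}
\la\;=\;V\int\frac{|\hat D(k)|^3}{\ka(k)^{M}}\,dk,\qquad D=f/V,\qquad
\ka=1-\hat D\in[0,2].
\end{equation}
Here $M$ is an absolute integer fixed below, $dk$ includes the factor $(2\pi)^{-d}$, and $k$
ranges over $\R^d$ or $[-\pi,\pi]^d$. The letters $C,c>0$ and the symbol $O$ involve absolute
constants only, unless stated otherwise. In particular these constants do not depend on $d$ or $U$.

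The proof adapts the lace expansion \cite{BS} in the form used for trees in
\cite{HS1,HS2,HoS}, with a bootstrap in the manner of \cite{BC}. We apply it directly to the
Mayer coefficients, in the original space. All the estimates are proved below.

\gap

We begin with the tree identity. Let $\tau$ be a tree on $\{1,\dots,n\}$ whose edges carry
labels $s_e\in[0,1]$. For a pair $ab$ that is not an edge, let $s_{ab}$ be the smallest label on
the path from $a$ to $b$, and set
$$
w=\prod_{ab\notin\tau}\bigl(1-s_{ab}\,f(x_a-x_b)\bigr)\;\in[0,1].
$$
The formula of Brydges--Kennedy and Abdesselam--Rivasseau \cite{BK,AR} gives
\begin{equation}\label{tree}
\sum_g\prod_{ab\in g}\bigl(-f(x_a-x_b)\bigr)
=(-1)^{n-1}\sum_\tau\prod_{ab\in\tau}f(x_a-x_b)\int w\prod_{e\in\tau}ds_e .
\end{equation}
It can also be seen by Penrose's partition argument \cite{Pe}. Give independent uniform labels to all
pairs, and group the graphs by their spanning tree of largest total label. The graphs with tree
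$\tau$ consist of $\tau$ and any set of pairs $ab$ with label below $s_{ab}$. Summing over these
sets and averaging over the labels outside $\tau$ yields \eqref{tree}.

Thus $b_n=(-V)^{n-1}a_n/n!$ with $a_n=\sum_\tau\mathbb{E}\,w$, where the edges carry independent
increments of law $D$ and independent uniform labels. A tree with these data will be called a
\emph{polymer}, and is given weight $t^nw/n!$, where $t=-Vz$. Let
$$
r=\sum_n n\,\frac{a_nt^n}{n!}=-V\rho,\qquad \chi=t\,r',\qquad \chi_3=t\,\chi'
$$
be the total weights of polymers with one, two and three marked vertices. Marks are ordered and
may coincide. These series have radius of convergence $t_c=VR$, and $t_c\ge1/e$ because
$a_n\le n^{n-2}$.

Let $G$ be the measure, of mass $\chi$, that records the displacement between two marks. By
\eqref{tree}, $-\hat G(k)/V$ is the Fourier transform of the truncated density--density
correlation of the gas. With $\delta$ the unit mass at the origin, put
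$$
Q=\delta+D*G,\qquad S=D*Q=D+D*G*D .
$$

The \emph{skeleton} of a marked polymer is the smallest subtree containing the marks. Deleting
its edges leaves a rooted polymer, called a \emph{rib}, at each skeleton vertex. A \emph{chord}
is a pair of distinct skeleton vertices, and it \emph{covers} the edges of the path between
them. For a chord $c$, let $1-u_c$ be the product of the factors of $w$ that involve one vertex
from each of its two ribs. Then $u_c$ depends only on these two ribs and on the covered edges, and
\begin{equation}\label{u}
0\le u_c\le 1,\qquad u_c\le\sum_{a,b}f(x_a-x_b),
\end{equation}
the sum being over non-adjacent vertices $a,b$, one in each rib.

By the product rule for exponential generating functions, a sum over marked polymers is a sum over
skeleton shapes. The skeleton edges carry independent increments and labels, each vertex carries
an independent rib of total weight $r$, and the whole is multiplied by $\prod_c(1-u_c)$.
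Discarding the factors that connect one rib, and the parts on different sides of it, to each
other gives
\begin{equation}\label{drop}
G\le rQ,\qquad t\,\partial_tG\le\chi\,Q*Q,\qquad \chi_3\le r(1+\chi)^3 ,
\end{equation}
coefficient by coefficient in $t$. In particular
\begin{equation}\label{SD}
S-D\le r\,D*D*Q,\qquad t\,\partial_tS\le\chi\,S*S .
\end{equation}

The last inequality in \eqref{drop} also shows that
\begin{equation}\label{div}
\chi(t_c)=\infty\quad\text{if }t_c<\infty .
\end{equation}
Indeed, every partial sum $y$ of the series $\chi$ satisfies $ty'\le(1+y)^4$, so
$(1+y)^{-3}$ decreases by at most $3\log(t/t_c)$ between $t_c$ and $t$. If $\chi(t_c)$ were
finite, the partial sums would stay bounded at some $t>t_c$.

\gap

We now turn the inequalities into identities. The skeleton of three marks is a \emph{star}: a
centre with three legs, possibly empty, ending at the marks. A path is a star with two empty
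legs. For a star define
$$
J=\sum_{\mathcal C}\prod_{c\in\mathcal C}(-u_c),
$$
where $\mathcal C$ runs over the sets of chords that together cover every edge. Define the
symmetric signed measure $K$ like $G$, and the series $\Gamma$ like $\chi_3$, with $J$ in place of
$\prod_c(1-u_c)$. The one-vertex star contributes $r\delta$ to $K$ and $r$ to $\Gamma$. We write
$K=r\delta+\Pi$.

Expand $\prod_c(1-u_c)$ as a sum over sets of chords, and cut each leg at its uncovered edge
nearest to the centre, if it has one. No chord of the set crosses a cut, so the pieces are
independent. Beyond a cut the chords are unrestricted and rebuild $G$. Hence, as power series in $t$,
\begin{equation}\label{identities}
G=K*Q,\qquad t\chi'=\Gamma\,(1+\chi)^3 .
\end{equation}

To estimate $J$, fix a star with at least one edge and a covering set $\mathcal C$. Number the
vertices of a non-empty leg $0,\dots,\ell$ from its tip to the centre. The \emph{reach} of a chord
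that covers an edge of this leg is the largest of these numbers on its path. Put $q_0=0$. As
long as $q_{h-1}<\ell$, select from $\mathcal C$ the chord $c_h$ of largest reach $q_h$ among those
covering the edge $\{q_{h-1},q_{h-1}+1\}$, breaking ties by a fixed order. Do this separately
for each leg, and let $L$ be the set of all selected chords.

The rule applied to $L$ makes the same selections. The covering sets that lead to $L$ are
therefore exactly those that contain $L$ and contain no chord that would have been preferred to one of
the $c_h$. Summing over them gives a factor $-u_c$ for each chord of $L$, and a factor $1-u_c$
for each chord that is neither selected nor preferred. Call \emph{nodes} the centre and the
endpoints of the chords of $L$. A selected or preferred chord passes through some $q_{h-1}$,
which is a node. Consequently
\begin{equation}\label{lace}
|J|\;\le\;\sum_L\;\prod_{c\in L}u_c\;{\prod_c}'(1-u_c),
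\end{equation}
where the primed product runs over the chords whose path contains no node.

The path of a chord of $L$ meets the paths of at most four others. This follows from three
observations.
\begin{itemize}
\item Within a leg, $c_h$ and $c_{h+2}$ are disjoint. Otherwise $c_{h+2}$ would have been
preferred to $c_{h+1}$.
\item Only the last chord of a leg can reach the centre or enter another leg.
\item If such a chord enters another leg and meets there a chord $c_h$ that is not the last one,
then it covers $\{q_h,q_h+1\}$ with maximal reach. So $c_{h+1}$ is the last chord of that leg.
\end{itemize}

Apply \eqref{u} to each chord of $L$, and enlarge the skeleton so that it contains the resulting
vertices $a,b$. Add these vertices and the new branch points to the nodes. The nodes cut the
enlarged skeleton into paths, which we call \emph{lines}. Keep only the factors of $w$ inside
each rib of the enlarged skeleton, and those between ribs interior to the same line. All of
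these are present in \eqref{lace}. Summation then gives $r$ for each node and $S$ for each line.

What remains is a sum over \emph{diagrams}. A diagram is a tree whose edges are the lines, with
the three marks and $N=|L|\ge1$ distinguished pairs of nodes $ab$. The lines between $a$ and $b$
form a \emph{loop}, and the value of the diagram is
$$
r^{\#\text{nodes}}\int\prod_{\text{lines }e}S(dy_e)\prod_{\text{loops}}
f\Bigl(\sum_{e\in\text{loop}}\pm y_e\Bigr).
$$
Since $a$ and $b$ are not adjacent, a line that forms a loop by itself carries $S-D$ instead of $S$.

Every line belongs to a loop, and a loop shares nodes with at most four others. Hence all
degrees are at most ten, and each loop has fewer than $m$ lines, for an absolute integer $m$.
A diagram is thus a tree of bounded degree with at most $mN$ edges, together with three marks and
a set of pairs at bounded distance. There are at most $C^N$ diagrams with $N$ loops.

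We set $M=m+3$ in \eqref{lambda}, and let $B(t)$ be the sum of the values of all diagrams. This
is a power series with non-negative coefficients, divisible by $t^2$. It majorizes, coefficient
by coefficient, both $\Gamma-r$ and the total variation $\|\Pi\|$.

\gap

We next bound the diagrams. For a measure $\mu$ write $\mu_k=(1-\cos k\cdot x)\,\mu$, so that
$\|D_k\|=\ka(k)$. We shall repeatedly use
\begin{equation}\label{cos}
1-\cos(\theta_1+\dots+\theta_j)\le j\sum_{i=1}^j(1-\cos\theta_i).
\end{equation}
For $0\le t<t_c$ define
$$
\ep(t)=\max\Bigl\{\|D*D*Q^{*m}*f\|_\infty\,,\;
\sup_{k:\,\ka(k)>0}\frac{\|D*D*Q_k*Q^{*m}*f\|_\infty}{\ka(k)}\Bigr\}.
$$
Apply \eqref{cos} to the increments along the skeleton, and discard the interaction across the
weighted edge. This gives $\|Q_k\|\le2(1+\chi)\chi_3\,\ka(k)$, so $\ep(t)$ is finite. As a
supremum of power series with non-negative coefficients, it is convex and non-decreasing. It is
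therefore continuous on $[0,t_c)$.

We claim that there is an absolute $\ep_0>0$ such that $r\le2$ and $\ep\le\ep_0$ imply
\begin{equation}\label{diagrams}
B\le C\ep,\qquad tB'\le C\ep\chi,\qquad \|\Pi_k\|\le C\sqrt\ep\,\ka(k).
\end{equation}

Order the loops of a diagram, starting with a maximal family of loops without common lines.
This family has at least $N/5$ members, and its first member can be chosen at will. Assign each
line to the first loop containing it, and integrate the loops in reverse order, each over its
own lines. A loop with $j$ own lines gives a factor at most $\|S^{*j}*f\|_\infty$.

For $2\le j\le m$ this factor is at most $\ep$, because $S=D*Q$, $Q\ge\delta$ and $D$ is a
probability density. It is at most $1+2\ep$ for $j=1$, by \eqref{SD}, and at most $1$ for $j=0$.
A loop of the initial family owns all its lines. It gives at most $2\ep$, since it either has two
or more lines or carries $S-D$. Therefore
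$$
B\le\sum_{N\ge1}C^N\ep^{\lceil N/5\rceil}\le C\ep .
$$
By \eqref{SD}, the operator $t\partial_t$ either replaces one factor $r$ by $\chi$, or replaces
one line by two lines in series times $\chi$. There are $O(N)$ choices, and the loops still have
at most $m$ lines. The same argument then gives the second bound in \eqref{diagrams}.

For the third bound, use \eqref{cos} to place the weight $1-\cos$ on a single line, at the cost
of a factor $O(N^2)$. Put a loop containing that line first, and let $j$ be its number of lines. By
\eqref{SD} and \eqref{cos},
$$
S_k=D_k+(S-D)_k,\qquad (S-D)_k\le 3r\,(2D_k*S+D*D*Q_k),
$$
and the term $D_k$ is absent if $j=1$. The factor of the first loop is thus bounded by a constant
times a sum of terms
$$
\bigl(D*D*Q_k*S^{*(j-1)}*f\bigr)(0),\qquad \bigl(D_k*S^{*i}*f\bigr)(0)\quad(1\le i\le m).
$$
Each is at most $2\ep\ka(k)$, except that $i=1$ produces in addition $(D_k*F)(0)$, where $F=D*f$.

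To bound this last term, note that \eqref{cos} and $f\le1$ give $(1-\cos k\cdot y)F(y)\le4\ka(k)$
for every $y$. Moreover $\int DF\le\ep$, so the set $\{F>\sqrt\ep\}$ has $D$-measure at most
$\sqrt\ep$. Integrating separately over this set and its complement, we find
$$
(D_k*F)(0)=\int D(y)\,(1-\cos k\cdot y)\,F(y)\,dy\le5\sqrt\ep\,\ka(k).
$$
The other loops are estimated as before, and \eqref{diagrams} follows.

\gap

It remains to remove the assumptions behind \eqref{diagrams}. Suppose that $r\le2$ and
$\ep\le\ep_0$ at some $t<t_c$. We may take $\ep_0$ so small that \eqref{diagrams} gives $B\le1/2$
and $\|\Pi_k\|\le\ka(k)/4$. By \eqref{identities},
\begin{equation}\label{p}
p:=\hat K(0)=\frac{\chi}{1+\chi}\in[0,1),
\end{equation}
and so $r\le p+B\le3/2$. The same identity gives $\hat Q=(1-\hat D\hat K)^{-1}$, where
\begin{equation}\label{ir}
1-\hat D(k)\hat K(k)=(1-p)+p\,\ka(k)+\hat D(k)\bigl[\hat\Pi(0)-\hat\Pi(k)\bigr]
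\;\ge\;\ka(k)/4 .
\end{equation}
Hence $0<\hat Q\le4/\ka$.

We need a similar bound for $Q_k$. The symmetric measure $\mu=D*K$ has $\|\mu\|\le C$ and, by
\eqref{cos}, $\|\mu_k\|\le C\ka(k)$. Write $\hat Q_0,\hat Q_\pm$ and $\ka_0,\ka_\pm$ for the values at
$l$ and $l\pm k$. We have $\hat\mu(l\pm k)=\hat\mu(l)+\xi\mp\eta$, with
$$
\xi=\int\cos(l\cdot x)(\cos k\cdot x-1)\,\mu(dx),\qquad
\eta=\int\sin(l\cdot x)\sin(k\cdot x)\,\mu(dx).
$$
Here $|\xi|\le\|\mu_k\|$, and $\eta^2\le2\|\mu\|\,\|\mu_k\|$ by the Cauchy--Schwarz inequality. From
$\hat Q=(1-\hat\mu)^{-1}$ we obtain
$$
-2\widehat{Q_k}(l)=\hat Q_++\hat Q_--2\hat Q_0
=\hat Q_0\bigl[\xi(\hat Q_++\hat Q_-)+2\eta^2\hat Q_+\hat Q_-\bigr].
$$
Therefore $|\widehat{Q_k}(l)|\le C\ka(k)/(\ka_0\ka_+\ka_-)$. Fourier inversion, $\ka\le2$ and
$M=m+3$ now give
$$
\ep(t)\le C\,\sup_k\,V\!\int|\hat D(l)|^3\bigl(\ka_0^{-M}+\ka_+^{-M}+\ka_-^{-M}\bigr)\,dl\le C\la .
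$$
The last step uses
$$
|\hat D(l)|^3\ka_\pm^{-M}\le2^M|\hat D(l)|^3+8\,|\hat D(l\pm k)|^3\ka_\pm^{-M},
$$
which follows by distinguishing whether $\hat D(l\pm k)$ is below or above $1/2$.

Assume from now on that $\la$ is smaller than a suitable absolute constant. We have shown that
$r\le2$ and $\ep\le\ep_0$ imply $r\le3/2$ and $\ep\le C\la\le\ep_0/2$. At $t=0$ we have $r=0$ and
$\ep=\|D*D*f\|_\infty\le2^M\la$. By continuity the stronger bounds hold on all of $[0,t_c)$. Since
$r\ge t$, the radius $t_c$ is finite, and
\begin{equation}\label{final}
r(t_c)\le\tfrac32,\qquad B(t_c)\le C\la,\qquad tB'\le C\la\chi,\qquad
\|\Pi_k\|\le C\sqrt\la\,\ka(k).
\end{equation}

The radius can be read off at once. The series $B$ is divisible by $t^2$ and $t_c\ge1/e$, so
$|p-r|\le B(t)\le C\la t^2\le C\la r^2$. By \eqref{p},
$$
\frac{d\log t}{dr}=\frac1\chi=\frac1p-1=\frac1r-1+O(\la).
$$
Since $r\sim t$ at the origin, $\log t=\log r-r+O(\la)$. By \eqref{div}, $p\to1$ as $t\uparrow t_c$.
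Hence
\begin{equation}\label{tc}
r(t_c)=1+O(\la),\qquad e\,t_c=1+O(\la).
\end{equation}

\gap

We come to the singularity. From here on let $x=t/t_c=-z/R$, and write $r=\sum r_nx^n$ and
$\Gamma=\sum\gamma_nx^n$. For a power series in $x$, let $\|\cdot\|_1$ be the sum of the moduli of
its coefficients. By \eqref{final}, $\|\Gamma-r\|_1\le C\la$.

The second identity in \eqref{identities} integrates exactly:
$$
(1+\chi)^{-2}=1-2\sum_{n\ge1}\frac{\gamma_n}{n}\,x^n .
$$
The right side vanishes at $x=1$, by \eqref{div}. Thus
\begin{equation}\label{H}
(1+\chi)^{-2}=(1-x)H(x),\qquad H_n=2\sum_{j>n}\frac{\gamma_j}{j},\qquad
H(1)=2\sum_j\gamma_j=2+O(\la),
\end{equation}
where the $H_n$ are the coefficients of $H$, and $H_0=1$.

Let $H^0$ be the series obtained on replacing $\gamma_n$ by $r^0_n=n^{n-1}e^{-n}/n!$, which
corresponds to $w=1$. These numbers are $O(n^{-3/2})$ and satisfy $\sum r_n^0=1$ and
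$\sum r_n^0/n=1/2$. A union bound over non-adjacent pairs gives
$a_n\ge n^{n-2}(1-n^2\|D*D*f\|_\infty)$, and hence $r_n\ge(1-C\la n^2)r_n^0$. It follows that
$$
\sum_n(r_n^0-r_n)_+\le\sum_n r_n^0\min\{1,C\la n^2\}\le C\la^{1/4}.
$$
Together with $\sum r_n=1+O(\la)$, this yields
$$
\|H-H^0\|_1\le2\sum_n|\gamma_n-r_n^0|\le C\la^{1/4}.
$$

We use two classical facts \cite{Zy}. The first is Fej\'er's lemma: a convex sequence decreasing
to zero satisfies $\frac12H^0_0+\sum_{n\ge1}H^0_n\cos n\theta\ge0$. It applies because $r_n^0/n$
decreases, and it shows that $\operatorname{Re}H^0\ge1/2$ on the closed unit disc. The second is the
Wiener--L\'evy theorem: if $\|H^0\|_1<\infty$, then $\|\Phi(H^0)\|_1<\infty$ for any $\Phi$
analytic near the values that $H^0$ takes on that disc. Truncating $(H^0)^{-1/2}$, we obtain a fixed
polynomial $\psi$ with $\psi(0)=1$ and $\|1-\psi^2H^0\|_1\le1/4$. For small $\la$,
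$$
v=1-\psi^2H\qquad\text{satisfies}\qquad\|v\|_1\le1/2 .
$$

In particular $c\le|H|\le C$ on the closed disc, and $\chi\le C(1-x)^{-1/2}$ for $0\le x<1$. By
\eqref{final}, $\sum_jj|\gamma_j|x^j\le\chi+tB'\le C(1-x)^{-1/2}$. The choice $x=1-1/(2n)$ gives
$\sum_{j\le n}j|\gamma_j|\le C\sqrt n$. Summing over dyadic blocks in \eqref{H}, we get
$|H_n|\le Cn^{-3/2}$, and hence $|v_n|\le Cn^{-3/2}$.

In any term of the $n$-th coefficient of $v^j$, one of the $j$ indices is at least $n/j$. That
coefficient is therefore at most $Cj^{5/2}2^{-j}n^{-3/2}$ in modulus. Expanding
$h=\psi\,(1-v)^{-1/2}$ by the binomial series, we conclude that
\begin{equation}\label{h}
1+\chi=\frac{h(x)}{\sqrt{1-x}},\qquad |h_n|\le C(n+1)^{-3/2},\qquad
h(1)=H(1)^{-1/2}=\frac{1+O(\la)}{\sqrt2}.
\end{equation}

The coefficients $\omega_n$ of $(1-x)^{-1/2}$ satisfy $\omega_n=(\pi n)^{-1/2}+O(n^{-3/2})$, and
$|\omega_{n-j}-\omega_n|\le Cjn^{-3/2}$ for $j\le n/2$. Splitting the convolution at $j=n/2$, we obtain
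$$
\frac{n^2a_nt_c^n}{n!}=\sum_{j\le n}h_j\,\omega_{n-j}=\frac{h(1)}{\sqrt{\pi n}}+O(1/n).
$$
The bound on $h_n$ also gives $|h(x)-h(1)|\le C|1-x|^{1/2}$ on the closed disc. Thus
$\chi=h(1)(1-x)^{-1/2}+O(1)$ there, and integrating $x\,dr/dx=\chi$ gives the behaviour of $r$ near
$x=1$.

Finally, for $1/2\le x<1$ the function $\hat K=r+O(\la)$ lies between two positive constants. By
\eqref{ir} and \eqref{final}, $1-\hat D\hat K$ is then comparable to $(1+\chi)^{-1}+\ka$. This
determines the size of $\hat G=\hat K\hat Q$. We have proved the following.

\medskip\noindent
{\bf Theorem.} {\it There are absolute constants $M$ and $\la_0>0$ with the following property.
Let $U\ge0$ be an even pair potential on $\R^d$ or $\Z^d$, with $0<V<\infty$, for which the number
$\la$ in \eqref{lambda} is at most $\la_0$. Then
$$
R=\frac{1+O(\la)}{eV},
$$
and there is a constant $A=(1+O(\la))/\sqrt{2\pi}$ such that, for all $n\ge1$,
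$$
b_n=(-1)^{n-1}\,\frac AV\,R^{-n}\,n^{-5/2}\bigl(1+O(n^{-1/2})\bigr).
$$
The density extends continuously to the disc $|z|\le R$, and its derivative extends continuously
to every point of this disc except $-R$. Moreover $V\rho(-R)=-1+O(\la)$, and throughout the disc
$$
V\rho(z)=V\rho(-R)+2\sqrt\pi\,A\,(1+z/R)^{1/2}+O\bigl(|1+z/R|\bigr).
$$
For real $z\in(-R,-R/2]$ and all $k$, the correlation function obeys
$$
\frac{c}{(1+z/R)^{1/2}+\ka(k)}\;\le\;\hat G(k)\;\le\;\frac{C}{(1+z/R)^{1/2}+\ka(k)} .
$$}

\noindent
Thus $\phi=3/2$. When $\ka$ is quadratic at the origin, the last display shows that the
correlation length read off from $\hat G$ diverges as $(1+z/R)^{-1/4}$.

\gap

Let us verify the criterion, first for spheres of unit diameter in $\R^d$. Denote the volume of
the unit ball by $V_d$, and write $D_1,\ka_1$ for the corresponding $D,\ka$. Two unit balls at
distance $y\le2$ intersect inside a ball of radius $(1-y^2/4)^{1/2}$. The Cauchy--Schwarz inequality
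and Plancherel's formula therefore give
\begin{equation}\label{ball}
\Bigl(V_d\int|\hat D_1|^3\,dk\Bigr)^2\le V_d\,\|D_1*D_1\|_2^2
\le d\int_0^2y^{d-1}\Bigl(1-\frac{y^2}4\Bigr)^d dy\le2d\Bigl(\frac4{3\sqrt3}\Bigr)^{d-1}.
\end{equation}

Put $d'=d+2$. One coordinate of a uniform point in the ball has second moment $1/d'$ and fourth moment at
most $3/d'^2$. Its density is symmetric, unimodal, and bounded by $\sqrt{d'/2\pi}$. For $|k|^2\le2d'$,
Taylor's formula gives $\ka_1\ge|k|^2/4d'$. For $|k|^2\ge2d'$, integration by parts gives
$|\hat D_1|\le1/\sqrt\pi$. Hence $\ka_1\ge\frac14\min\{1,|k|^2/d'\}$.

The same two estimates cover every radially non-increasing $U\ge0$ with $0<V<\infty$. In that case
$f$ is a mixture of indicators of balls, whose radii $a$ are distributed according to a measure
$\nu$ of mass at most one. Since $\la$ is invariant under dilations, we may assume
$\int a^d\,\nu(da)=1$. Then $V=V_d$ and $\hat D(k)=\int\hat D_1(ak)\,a^d\,\nu(da)$. By the inequalities
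of Minkowski and H\"older,
$$
\|\hat D\|_3\le\|\hat D_1\|_3\int a^{2d/3}\,\nu(da)\le\|\hat D_1\|_3 .
$$
The radii $a\ge1/2$ carry at least half of the probability $a^d\nu(da)$, so
$\ka\ge\frac1{32}\min\{1,|k|^2/d'\}$. Using \eqref{ball} and $V_d\le(2\pi e/d)^{d/2}$, we find for $d>2M$
$$
\la\le C\,V_d\int|\hat D_1|^3\,dk+C\,V_d\int_{|k|^2<d'}\Bigl(\frac{d'}{|k|^2}\Bigr)^{M}dk
\le C\sqrt d\,\Bigl(\frac4{3\sqrt3}\Bigr)^{d/2}+C\Bigl(\frac e{\sqrt d}\Bigr)^d=O(0.88^d).
$$
There is thus one dimension $d_0$ from which on the theorem applies to all these potentials, at
all temperatures. This proves \eqref{main}. Through \cite{BI}, it also gives the $n^{-5/2}$ law for
continuum branched polymers in high dimension.

For the nearest-neighbour hard-core gas on $\Z^d$ we have $V=2d+1$ and
$\hat D=(1+2\sum_j\cos k_j)/V$, so that $\int\hat D^6\,dk=O(d^{-3})$. The function $\ka$ is at least
$2/3$ times the average of the numbers $1-\cos k_j$. Jensen's inequality, applied to the subsets of
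$4M+1$ coordinates, bounds $\int\ka^{-2M}dk$ uniformly in $d>4M$. By the Cauchy--Schwarz inequality
$\la=O(d^{-1/2})$. The theorem applies for large $d$, and $R$, which is the threshold of the
Lov\'asz local lemma on $\Z^d$ \cite{SS}, equals $(1+O(d^{-1/2}))/(2ed)$.

For hard spheres, \eqref{main} shows that the lower estimate in \eqref{classical} is
asymptotically exact. The gain over it, which \cite{FPS} found to be at least about $40\%$ in the
plane, disappears exponentially fast with the dimension. We have not computed $d_0$, and our
estimates do not reach the predicted range $d>6$. They do not apply to hard spheres in
dimensions two and three. The existence of a freezing transition at positive activity remains open in
every Euclidean dimension $d\ge2$ (see \cite{BMP}).

\end{document}
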